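\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title[The golden rule for the Quantum Loschmidt Echo]{The Fermi golden rule for the Quantum Loschmidt Echo on negatively curved surfaces}
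\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a classically chaotic system, the Quantum Loschmidt Echo of a weak perturbation $\eps V$ is expected to decay exponentially on the time scale $\hbar^2/\eps^2$, at a rate equal to the classical variance of $V$. We prove this golden rule for almost every negatively curved metric on a closed surface, with respect to a Gaussian measure on a conformal class. The formula is uniform up to times $\hbar^{-\nu}$, far beyond the Ehrenfest time, and it holds at once for all coherent states and all Lagrangian states. We also show that almost all Laplace eigenfunctions spread over the perturbed spectrum according to the Breit--Wigner law.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected surface of negative curvature and let $V\in\cC^\infty(M,\IR)$. Following Peres~\cite{Pe84}, we start the equations
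\begin{equation}\label{e:schrodinger}
i\hbar\partial_tu_\hbar=-\frac{\hbar^2\Delta_g}{2}u_\hbar\qquad\text{and}\qquad
i\hbar\partial_tu_\hbar^\eps=\Big(-\frac{\hbar^2\Delta_g}{2}+\eps_\hbar V\Big)u_\hbar^\eps
\end{equation}
from one normalized state $\psi_\hbar$, and we compare the solutions through the Quantum Loschmidt Echo
$$\cE_{\hbar,\eps}(t):=\left|\la u_\hbar^\eps(t),u_\hbar(t)\ra\right|^2.$$
Peres expected the law of decay of this function to reflect the classical dynamics. Nothing happens before the time $\hbar/\eps_\hbar$. On the flat $2$-torus, Rivi\`ere and Uebersch\"ar~\cite{RU17} computed the limit of the echo at that time for $\hbar^2\ll\eps_\hbar\ll\hbar$, and they found that it is still $1$ for many initial data. Their method relies on integrability and stops at this first time scale.

For a \emph{chaotic} flow, physicists have a precise prediction for the later decay. Let $\varphi^t$ be the geodesic flow and $\mu$ the Liouville probability measure on $S^*M$, and set
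$$\overline V:=\int_{S^*M}Vd\mu,\qquad \sigma_g^2(V):=\int_\IR\int_{S^*M}(V-\overline V)\,(V\circ\varphi^s-\overline V)\,d\mu\, ds.$$
The \emph{Fermi golden rule}~\cite{JSB01,CT02,PZ02,GPSZ06} asserts that, for $\hbar^{3/2}\ll\eps_\hbar\ll\hbar$ and for states of unit speed,
\begin{equation}\label{e:golden}
\cE_{\hbar,\eps}(t\tau_\hbar)\simeq e^{-t\sigma_g^2(V)},\qquad\text{where}\quad\tau_\hbar:=\frac{\hbar^2}{\eps_\hbar^2}.
\end{equation}
Formally, the perturbation attaches the phase $\frac{\eps_\hbar}{\hbar}\int V\circ\varphi^sds$ to each geodesic, and~\eqref{e:golden} is the central limit theorem for this phase. The difficulty is that $\tau_\hbar$ exceeds every multiple of the Ehrenfest time $|\log\hbar|$ as soon as $\eps_\hbar\ll\hbar|\log\hbar|^{-1/2}$. One then has to control the interference between exponentially many trajectories.

In this article, we prove~\eqref{e:golden} for \emph{almost every} negatively curved metric, in a range
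\begin{equation}\label{e:size}
\hbar^{1+\frac\nu3}\leq\eps_\hbar\ll\frac{\hbar}{|\log\hbar|},
\end{equation}
where $\nu>0$ depends on the metric. The metric is drawn once and is independent of $\hbar$. The conclusion involves no average over the metric, the perturbation, the initial state or the time.

To our knowledge, the golden rule had not been proved beyond logarithmic times for a Schr\"odinger operator with chaotic classical limit. Wave packets are treated up to the Ehrenfest time in~\cite{BS06,CR07}, and Zoll manifolds in~\cite{MR16}. On hyperbolic surfaces, Eswarathasan and Rivi\`ere~\cite{ER17} and Rivi\`ere~\cite{Ri16} consider strong perturbations at logarithmic times, and the second of these works shows that the echo drops below $1$. The results of Ingremeau and Vogel~\cite{IV23} and of Moy~\cite{Mo26} on $\hbar$-dependent random perturbations of Anosov systems also concern at most logarithmic times. Exponential decay of the echo was proved by Erd\H{o}s, Henheik and Kolupaiev~\cite{EHK24} for deformed Wigner matrices, a mean field model with no classical dynamics.

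\section{Main results}\label{s:main}

We first say what ``almost every'' means. Fix a smooth metric $g_0$ of negative curvature on $M$ and a real orthonormal basis $(e_N)_{N\geq1}$ with $-\Delta_{g_0}e_N=k_N^2e_N$ and $k_N$ nondecreasing. Given $\varsigma,\gamma>0$ and independent standard Gaussian variables $Z_N$, we set, as in~\cite{CJW14},
\begin{equation}\label{e:field}
g=e^{2w}g_0,\qquad w=\varsigma\sum_{N\geq1}(1+k_N^2)^{-\gamma/2}Z_Ne_N.
\end{equation}
Almost surely $w\in\cC^k$ for every $k<\gamma-2$. Every $\cC^k$ neighborhood of a smooth metric conformal to $g_0$ has positive probability. The probability that $g$ is negatively curved is thus positive, and it tends to $1$ as $\varsigma\to0$.

As in~\cite{RU17}, the initial data are normalized in $L^2(M,g)$ and oscillate at the frequency $\hbar^{-1}$:
\begin{equation}\label{e:osc}
\lim_{R\to+\infty}\limsup_{\hbar\to0^+}\left\|\psi_\hbar-\mathbf 1_{[1/R,R]}(-\hbar^2\Delta_g)\psi_\hbar\right\|=0.
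\end{equation}
No law of decay can hold for all such data (Remark~\ref{r:necessary}), as one has to exclude states that are built from the propagators. We do so by fixing, before $w$ is drawn, an arbitrary sequence $\cF=(f_N)_{N\geq1}$ of nonzero elements of $L^2(M)$. A family $(\psi_\hbar)_{\hbar\to0^+}$ is called \emph{$\cF$-simple} if
$$\forall\kappa>0,\qquad\lim_{\hbar\to0^+}\ \min\left\{\|\psi_\hbar-f_N\|:N\leq\exp(\hbar^{-\kappa})\right\}=0.$$
Any sequence $(\psi_{\hbar_N})_{N\ge1}$ that is given in advance, with $\hbar_N\leq N^{-c}$ for some $c>0$, is simple for $f_N=\psi_{\hbar_N}$. Moreover, one choice of $\cF$ makes all coherent states and all Lagrangian states simple, see section~\ref{s:examples}.

\begin{theo}\label{t:main}
There is a universal $\gamma_0$ with the following property. Let $\gamma\geq\gamma_0$ and fix $\cF$. For almost every metric~\eqref{e:field} of negative curvature, there exists $\nu>0$ such that
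$$\lim_{\hbar\to0^+}\sup_{0\leq t\leq\hbar^{-\nu}}\left|\la u_\hbar^\eps(t),u_\hbar(t)\ra-e^{\frac{it\eps_\hbar\overline V}{\hbar}}\Big\la\psi_\hbar,\exp\Big(-\frac{t}{\tau_\hbar}\frac{\sigma_g^2(V)}{2\hbar\sqrt{-\Delta_g}}\Big)\psi_\hbar\Big\ra\right|=0$$
for every $V\in\cC^\infty(M,\IR)$ with $\sigma_g(V)>0$, every $0<\eps_\hbar\ll\hbar/|\log\hbar|$ and every normalized $\cF$-simple family satisfying~\eqref{e:osc}.
\end{theo}

Here the exponential is taken to be $0$ on constant functions. By the Liv\v{s}ic theorem and~\cite{GK80}, $\sigma_g(V)$ vanishes only when $V$ is constant. If~\eqref{e:size} holds and the data have a semiclassical measure $\mu_0$, the theorem gives, for all $t\geq0$,
\begin{equation}\label{e:limit}
\lim_{\hbar\to0^+}\cE_{\hbar,\eps}(t\tau_\hbar)=\left(\int_{T^*M}e^{-\frac{t\sigma_g^2(V)}{2|\xi|_g}}\mu_0(dx,d\xi)\right)^2.
\end{equation}
This is~\eqref{e:golden} when $\mu_0$ is carried by $S^*M$. The uniformity in $t$ also rules out macroscopic revivals before the time $\hbar^{-\nu}$.

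Our second result deals with eigenfunctions, which depend on $g$ and need not be simple.

\begin{theo}\label{t:BW}
Let $\gamma\geq\gamma_0$. For almost every metric~\eqref{e:field} of negative curvature, the following holds with the same $\nu$. Suppose that $\sigma_g(V)>0$ and that~\eqref{e:size} is satisfied. Let $(\phi_j)$ be an orthonormal basis with $-\Delta_g\phi_j=\lambda_j^2\phi_j$, and let $u_j$, $u_j^\eps$ solve~\eqref{e:schrodinger} with initial condition $\phi_j$. Then, for every $t\geq0$,
$$\lim_{\hbar\to0^+}\hbar^2\sum_{1\leq\hbar\lambda_j\leq2}\left|\la u_j^\eps(t\tau_\hbar),u_j(t\tau_\hbar)\ra-e^{\frac{it\hbar\overline V}{\eps_\hbar}}e^{-\frac{t\sigma_g^2(V)}{2\hbar\lambda_j}}\right|^2=0.$$
\end{theo}

The sum has about $\hbar^{-2}$ terms. By Fourier transform, for a set of $j$ of density one, the spectral measure of
$$\frac{\hbar}{\eps_\hbar^2}\Big(-\frac{\hbar^2}{2}(\Delta_g+\lambda_j^2)+\eps_\hbar(V-\overline V)\Big)$$
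in the state $\phi_j$ is asymptotically the Cauchy law of half-width $\sigma_g^2(V)/(2\hbar\lambda_j)$. This is the Breit--Wigner law, which Wigner obtained for a random matrix model~\cite{Wi55}.

Let us state what is not proved. The exponent $\nu$ is small, so we do not reach the expected threshold $\eps_\hbar=\hbar^{3/2}$. The metrics have finite, though arbitrarily high, regularity. We say nothing about any prescribed metric, nor about the Lyapunov regime of strong perturbations~\cite{JP01}.

The proof goes as follows. For each $\hbar$, we extract from $w$ a sparse family of very weak independent bumps, called scatterers. A random state is called \emph{outgoing} if each of its microlocal pieces is independent of a scatterer that lies ahead of it. Averaging over this one variable equidistributes the piece in a small fraction of the Ehrenfest time. The piece is then unlikely to face a scatterer on which the state already depends, so the state is outgoing again. By unitarity the errors add up instead of multiplying, which gives access to polynomial times. Equidistribution only shows that the derivative of the overlap vanishes to first order in $\eps_\hbar/\hbar$ when $\overline V=0$. The next order, which we compute, is the golden rule. All the estimates tolerate a weight on the probability space, and this turns them into bounds on the probability of failure that are small enough for an almost sure statement.

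Several ideas are borrowed. The fact that a random perturbation spreads a trajectory along the unstable direction comes from~\cite{ER17}. Avoiding recollisions is the principle of Gallavotti's analysis of the Lorentz gas~\cite{Ga69}. Reading the dependence of a state on the randomness as a record of its past is reminiscent of~\cite{Zh19,MH24} in quantum information. Lemma~\ref{l:dispersion} is a weak form of the dispersive estimate of~\cite{An08,AN07}, proved with defining functions in the spirit of~\cite{Dy16}. The iteration in paragraph~\ref{ss:concentration} resembles that of~\cite{GM83}.

\subsection*{Organization of the article}
Section~\ref{s:examples} applies Theorem~\ref{t:main} to the usual initial data. Section~\ref{s:classical} introduces the scatterers and contains the classical estimates. Section~\ref{s:outgoing} shows that solutions become outgoing and remain so. The two theorems are proved in section~\ref{s:proof}, and appendix~\ref{a:sc} lists the semiclassical tools. Scalar products are antilinear in the first argument, and $a_\hbar\ll b_\hbar$ means $a_\hbar/b_\hbar\to0$.

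\section{Examples of initial data}\label{s:examples}

\subsection{Coherent states and Lagrangian states}
Fix a finite atlas with a partition of unity $(\chi^i)$, and consider the functions given in a chart by
\begin{equation}\label{e:atom}
\chi^i(x)\,\lambda_\hbar\,a_\hbar(\lambda_\hbar(x-x_\hbar))\,e^{iS_\hbar(x)/\hbar}.
\end{equation}
Here $1\leq\lambda_\hbar\leq\hbar^{-1}$, the point $x_\hbar$ is bounded, $a_\hbar$ stays in a compact subset of $L^2(\IR^2)$, and the real function $S_\hbar$ is bounded in $\cC^\infty$.

\begin{prop}\label{p:simple}
There exists $\cF$ for which every sum of a bounded number of terms~\eqref{e:atom} is $\cF$-simple.
\end{prop}
\begin{proof}
Fix a sequence $(a_m)$ in $\cC_c^\infty(\IR^2)$ that is dense in $L^2$. Consider the nonzero finite sums of functions $\chi^i\lambda a_m(\lambda(x-x_0))e^{iS}$, where $\lambda$, $x_0$ and the coefficients of the polynomial $S$ are rational. List them by increasing length of their binary description. To approximate~\eqref{e:atom} with a given accuracy, finitely many $a_m$ suffice, together with $\cO(|\log\hbar|)$ digits for $\lambda$ and $x_0$. By Jackson's theorem, $S_\hbar/\hbar$ is within $\hbar$ of a polynomial of degree $\cO(\hbar^{-\kappa/10})$, each coefficient of which requires $\cO(\hbar^{-\kappa/10})$ digits. The whole description has length $o(\hbar^{-\kappa})$.
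\end{proof}

Formula~\eqref{e:limit} now gives the following.

\begin{prop}
Let $\gamma\geq\gamma_0$. For almost every metric~\eqref{e:field} of negative curvature, the following limits hold for normalized data, whenever $\sigma:=\sigma_g(V)>0$ and~\eqref{e:size} is satisfied.
\begin{enumerate}
\item For a coherent state centered at any $(x_0,\xi_0)$ with $\xi_0\neq0$, one has $\cE_{\hbar,\eps}(t\tau_\hbar)\to e^{-t\sigma^2/|\xi_0|_g}$.
\item For a Lagrangian state $ae^{iS/\hbar}$ with $dS\neq0$ almost everywhere on $\supp a$, one has
$$\cE_{\hbar,\eps}(t\tau_\hbar)\to\Big(\int_M|a|^2e^{-\frac{t\sigma^2}{2|dS|_g}}d\mathrm{vol}_g\Big)^2.$$
\item For a finite superposition of coherent states centered at distinct points of $S^*M$, one has $\cE_{\hbar,\eps}(t\tau_\hbar)\to e^{-t\sigma^2}$.
\end{enumerate}
\end{prop}

The centers may be chosen after the metric, for instance on its closed geodesics. On the torus, by contrast, two coherent states on closed geodesics can produce periodic revivals~\cite[Sect.~3]{RU17}.

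\begin{rema}\label{r:necessary}
Some restriction on the data is needed. The overlap at time $\tau_\hbar$ equals $\la\psi_\hbar,W\psi_\hbar\ra$, where $W$ is unitary and almost commutes with frequency cutoffs. Given a unit vector $\psi$ satisfying~\eqref{e:osc}, put $\psi_z=\sum_{k<m}z^{-k}W^k\psi$ for $|z|=1$. Then $\|W\psi_z-z\psi_z\|\leq2$, while the mean of $\|\psi_z\|^2$ over $z$ is $m$. Letting $m\to\infty$ slowly, we get data whose echo at time $\tau_\hbar$ tends to $1$.
\end{rema}

\section{Scatterers and classical dynamics}\label{s:classical}

Let $D$ be the integer of appendix~\ref{a:sc}, and set $r=D+10$ and $\gamma_0=r+3$. Then $w\in\cC^r$ almost surely. We identify $S^*M$ with the bundle of directions, and its subsets with cones in $T^*M$.

\subsection{Uniform classes of metrics}
On the universal cover of a negatively curved metric, we use polar coordinates $g=ds^2+J(s,\alpha)^2d\alpha^2$ around an arbitrary point. We write $dy=Jd\alpha$ for the arclength on circles, $\partial_y=J^{-1}\partial_\alpha$, and $\varkappa=\partial_sJ/J$. We denote by $\rho_\alpha(s)\in S^*M$ the projection of the covector $ds$ at $(s,\alpha)$. On $\{s\geq1\}$, one has
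\begin{equation}\label{e:polar}
c\leq\varkappa\leq C,\qquad|\partial_y\log J|\leq C,
\end{equation}
and the covariant derivatives of $\varkappa$ and $\partial_s$ are bounded up to order $D+4$. Indeed, $\varkappa$ solves the Riccati equation and $[\partial_s,\partial_y]=-\varkappa\partial_y$. Hence $\partial_y^k\varkappa$ and $\partial_y\log J$ solve linear equations in $s$ with positive damping and, by induction, with bounded sources. The constants depend only on $\|w\|_{\cC^r}$ and on a negative upper bound for the curvature.

Let $\cG_n$ be the set of $w$ such that $\|w\|_{\cC^r}\leq n$, the curvature is at most $-1/n$, and
\begin{equation}\label{e:mixing}
\Big|\int f'\,f\circ\varphi^td\mu\Big|\leq ne^{-t/n}\|f\|_{\cC^1}\|f'\|_{\cC^1},\qquad
\Big|\int_{I}f(\rho_\alpha(s+t))dy\Big|\leq ne^{-t/n}\|f\|_{\cC^1}.
\end{equation}
These bounds are required for all $t\geq0$, all $f,f'\in\cC^1(S^*M)$ with $\int fd\mu=0$, and all arcs $I$ of length at most $1$ in a circle of radius $s\geq1$. The set $\cG_n$ is closed in $\cC^r$.

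\begin{lemm}
Every $w\in\cC^r$ that defines a negatively curved metric lies in some $\cG_n$.
\end{lemm}
\begin{proof}
Contact Anosov flows of class $\cC^4$ mix H\"older observables exponentially fast~\cite{Do98,Li04}. This gives the first bound, and the second follows by the usual thickening argument. The weak stable foliation of a volume preserving $\cC^3$ Anosov flow in dimension three is $\cC^{1+c}$ for some $c>0$~\cite{HK90}. By~\eqref{e:polar}, the lifted arcs are uniformly $\cC^2$ and uniformly transverse to it. After cutting them into short pieces, we thus have uniform $\cC^{1+c}$ charts $(y,z)\in\IR\times\IR^2$ in which the arc is $\{z=0\}$ and the leaves are $\{y=\text{const}\}$. For $|z|\leq\eta$, the values of $f\circ\varphi^t$ at $(y,z)$ and at $(y,0)$ differ by $\cO(\eta\|f\|_{\cC^1})$, uniformly in $t\geq0$. Up to this error, we may replace the arclength measure on $I$ by its mollification at scale $\eta$. The latter has a density of H\"older norm $\cO(\eta^{-3})$ with respect to $\mu$. We apply exponential mixing and take $\eta=e^{-c't}$ with $c'$ small.
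\end{proof}

From now on $n$ is fixed and $\hbar$ is small. We set
$$\ell:=\hbar^\beta,\qquad\Lambda:=|\log\ell|.$$
Fix $\tau>0$ such that $1000\tau$ is smaller than $1$ and than the injectivity radius of each metric in $\cG_n$. Put $R=c_*\Lambda$, with $c_*$ so small that, for these metrics, $\|d\varphi^s\|\leq\ell^{-1/4}$ on $S^*M$ for $|s|\leq10R$, and balls of radius $10R$ in the cover have area at most $\ell^{-1/4}$. We shall choose, in this order, a large length $s_*$, a large exponent $A\geq10$, a large multiple $L$ of $\Lambda$, and a small $\beta>0$. The constants $c,C>0$ may change from line to line. \emph{The exponents in $\ell^{c}$, $\ell^{-C}$ and $\Lambda^C$ never depend on $\beta$.}

\subsection{Extracting scatterers from the metric}\label{ss:scatterers}
Let $d$ be the distance of $g_0$, let $K=\lfloor\Lambda^4/\ell\rfloor$, and draw independent uniform points $x_1,\dots,x_K$ in $(M,g_0)$. We say that these \emph{centers} are well spread for a metric if:
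\begin{itemize}
\item[(P1)] for $\ell\leq\eta\leq1$, at most $\Lambda^5\eta/\ell$ centers lie within $\eta$ of any geodesic segment of length $1$;
\item[(P2)] on each geodesic segment of length $\Lambda^{-2}$, one of the functions $d(\cdot,x_j)$ has an interior minimum with value in $[\ell/3,2\ell/3]$.
\end{itemize}
For a given $w\in\cG_n$, this fails with probability at most $\ell^{-C}e^{-c\Lambda^2}$. Indeed, the expected number of centers in (P1) is at most $C\Lambda^4\eta/\ell$. The expected number of centers at distance between $0.4\ell$ and $0.6\ell$ from a segment as in (P2), facing its middle third, is at least $c\Lambda^2$. One applies Chernoff's bound to dyadic $\eta$ and to an $\ell^2$-net of segments.

Fix a smooth function $q$ with $q'<0$ on $[0,1)$ and $q=0$ on $[1,\infty)$. The \emph{scatterers} are
$$q_j(x):=\ell^Bq\big(d(x,x_j)^2/\ell^2\big),\qquad B:=A+\gamma+3.$$
The Cameron--Martin norm of~\eqref{e:field} is $\varsigma^{-1}\|\cdot\|_{H^\gamma}$, and $\sum_j\|q_j\|^2_{H^\gamma}\leq\varsigma^2$. By the Cauchy--Schwarz inequality, the covariance of $w$ dominates $\sum_jq_j\otimes q_j$. Given the centers, we can therefore realize $w$ as
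$$w_\omega:=w'+\sum_{j=1}^K\omega_jq_j,$$
where $w'$ is Gaussian and the $\omega_j$ are standard Gaussian variables, all independent. The sum has the law~\eqref{e:field} whatever the centers, so it is independent of them. With probability at least $1-2Ke^{-\Lambda^2/2}$, the vector $\omega$ lies in $\Omega:=[-\Lambda,\Lambda]^K$.

\textbf{Until paragraph~\ref{ss:conclusion}, the centers and $w'$ are frozen}, and $\Omega$ carries the conditioned Gaussian measure $\bP$, which is a product measure. We assume that there is $\omega^*\in\Omega$ such that $w_{\omega^*}\in\cG_n$ and the centers are well spread for the corresponding metric. We call it the \emph{reference metric} $g$. The symbols $\varphi^t$, $\mu$, $|\xi|$ refer to $g$, while $\varphi_\omega^t$, $|\xi|_\omega$ refer to $g_\omega=e^{2w_\omega}g_0$. The flows are generated by $|\xi|^2/2$ and $|\xi|_\omega^2/2$. We have
$$\forall\omega\in\Omega,\qquad\|w_\omega-w_{\omega^*}\|_{\cC^r}\leq\ell^A.$$
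We write $\bP_j$ and $\bE_j$ for integration in $\omega_j$ alone. All the estimates will be uniform in the frozen data.

\subsection{Targets}
Let $\rho\in S^*M$ and let $x(s)$ be the base point of $\varphi^s\rho$. We say that $j$ is a \emph{target} of $\rho$ if there is $s_0\in[\tau,5R]$ such that
\begin{itemize}
\item $s\mapsto d(x(s),x_j)$ has a local minimum at $s_0$, with value in $[\ell/3,2\ell/3]$;
\item $d(x(s),x_j)\geq2\ell$ for $s\in[0,s_0+s_*]$ with $|s-s_0|>\tau$.
\end{itemize}
Let $\cU_j\subset S^*M$ be the $\ell^2$-neighborhood of the set of covectors with target $j$. By (P1), each point belongs to at most $\Lambda^C$ of the sets $\cU_j$. For $H\subset\{1,\dots,K\}$, let $\cT(H)$ be the set of covectors all of whose targets are in $H$. This set is thin.

\begin{lemm}\label{l:thin}
There is a union $\Gamma(H)$ of at most $C(1+|H|)^2$ orbit segments of length at most $1$ such that, for $\rho\in\cT(H)$ and $0\leq s\leq4R+1$, the point $\varphi^s\rho$ is within $\ell\Lambda^4$ of $\Gamma(H)$.
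\end{lemm}
\begin{proof}
We put in $\Gamma(H)$ the closed orbits of length at most $s_*+3$, whose number is bounded. For each ordered pair of centers of $H$ whose $g$-distance lies in $[\tau,5\tau]$, we add the orbit segment that joins them, extended by $10\tau$ at both ends.

Let $\rho\in\cT(H)$ and $3\tau\leq s\leq4R+1$. Cut $[0,s+s_*+1]$ into $\cO(\Lambda)$ intervals of length at most $\tau$. Such an interval \emph{obstructs} a time $s_0\in[s-2\tau,s+2\tau]$ if it contains a time $s_0'$ with $|s_0'-s_0|>\tau$ and $d(x(s_0),x(s_0'))<3\ell$. By the choice of $\tau$, this forces $|s_0'-s_0|\geq100\tau$.

Suppose first that each interval obstructs a set of diameter at most $\Lambda^{-2}$. Then $[s-2\tau,s-\tau]$ and $[s+\tau,s+2\tau]$ both contain an unobstructed interval of length $\Lambda^{-2}$. The two centers provided by (P2) are targets of $\rho$, so they belong to $H$. Hence $\varphi^s\rho$ is within $C\ell$ of the segment that joins them.

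Otherwise, two short geodesic segments are $3\ell$-close at two points that are $\Lambda^{-2}$ apart. Then $\varphi^s\rho$ is within $C\ell\Lambda^2$ of $\pm\varphi^{s'}\rho$, for some $s'\in[-2\tau,s+s_*+2]$ with $|s'-s|\geq90\tau$. The minus sign is impossible, since $\varphi^{(s+s')/2}\rho$ would then be within $\ell^{1/2}$ of its opposite. If $s'>s$, the Anosov closing lemma puts $\varphi^s\rho$ within $C\ell\Lambda^2$ of one of our closed orbits.

Thus $\varphi^s\rho$ is within $C\ell\Lambda^2$ either of $\Gamma(H)$, or of $\varphi^{s'}\rho$ for some $-2\tau\leq s'\leq s-90\tau$. For $s=3\tau$ only the first case can occur, and, as the segments were extended, it then holds for all $s\in[-2\tau,3\tau]$. Starting from any $s$, we reach the first case in $\cO(\Lambda)$ steps.
\end{proof}

\subsection{Equidistribution by a single scatterer}
In this paragraph we fix $j$, a covector $\rho=(x,\xi)\in\cU_j$ with $1/4\leq|\xi|\leq4$, and the variables $\omega_k$ for $k\neq j$. We center the polar coordinates of $g$ so that $\rho$ has the direction $\rho_{\alpha_0}(1)$.

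\begin{lemm}\label{l:shadow}
If $s_*$ and $A$ are large enough, there is an angle $\Xi(\omega_j)$ with the following properties. For $0\leq t\leq2L$, the direction of $\varphi_\omega^t\rho$ is within $\ell^{A-1}$ of $\rho_\Xi(1+|\xi|t)$. The law of $\Xi$ under $\bP_j$ is within $\ell^2$, in total variation, of a Gaussian law with standard deviation at least $\ell^{B+1}$.
\end{lemm}
\begin{proof}
Put $\phi=w_\omega-w_{\omega^*}$ and $S=10L$. The $g$-geodesic curvature of a $g_\omega$-geodesic is the normal derivative of $\phi$. Parametrize the trajectory of $\rho$ by the radius $s$, and let $z$ be the tangent of its angle with $\partial_s$. Then
$$\alpha'=z/J,\qquad z'=(1+z^2)(-\varkappa z+\partial_y\phi-z\partial_s\phi),\qquad\alpha(1)=\alpha_0,\quad z(1)=0.$$
As $\varkappa\geq c$, we get $|z|\leq C\ell^A$ for all $s$. Set $\Xi=\alpha(S)$. Since $J(s,\alpha)\leq e^{-c(s'-s)}J(s',\alpha)$ for $s\leq s'$, the arc from $\alpha(s)$ to $\Xi$ on the circle of radius $s$ has length $\cO(\ell^A)$. The radius at time $t$ is $1+|\xi|t+\cO(L\ell^A)$. This proves the first claim.

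Let $Y=\partial_{\omega_j}\alpha$ and $Z=J^{-1}\partial_{\omega_j}z$. Both vanish at $s=1$. Differentiating the system, and using~\eqref{e:polar} and $|\partial_y\varkappa|\leq C$, we find
$$Y'=Z+\cO(\ell^A|Y|),\qquad Z'=-2\varkappa Z+J^{-1}\partial_yq_j+\cO\big(\ell^A(|Y|+|Z|+\ell^{B-1})\big).$$
Hence $|Y|+|Z|\leq\ell^{B-2}$ on $[1,S]$, and
\begin{equation}\label{e:kick}
\partial_{\omega_j}\Xi=\int_1^S\Big(\int_s^Se^{-2\int_s^{s'}\varkappa}ds'\Big)\frac{\partial_yq_j}{J}\,ds+\cO(\ell^{A+B-4}),
\end{equation}
where the integrand is evaluated along the trajectory. Up to $\cO(\ell^{B+10})$, both integrals can be stopped at a radius $C\Lambda$, with $C$ independent of $A$ and $L$. Below that radius, the trajectory is within $\ell^{A-C}$ of the ray $\{\alpha=\alpha_0\}$. For $A$ large, we thus have $\partial_{\omega_j}\Xi=\ell^B(\mathcal I+\cO(\ell^{10}))$, where $\ell^B\mathcal I$ is the integral~\eqref{e:kick} along this ray. The number $\mathcal I$ does not depend on $\omega$.

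The ray first crosses $\supp q_j$ at a radius $s_1\leq5R+2$. In $g_0$-normal coordinates at $x_j$, dilated by $\ell^{-1}$, it is asymptotically a straight line at a distance from the origin between $1/3$ and $2/3$. As $q'<0$ on $[0,1)$, the normal derivative of the bump has a constant sign on such a line. So this crossing contributes at least $c/J(s_1,\alpha_0)$ to $\mathcal I$ in modulus. The later crossings are $\tau$-separated and occur after the radius $s_1+s_*-1$. Together they contribute at most $Ce^{-cs_*}/J(s_1,\alpha_0)$. These constants do not depend on $s_*$, which we now fix so that $|\mathcal I|\geq c/J(s_1,\alpha_0)\geq\ell$. Then $\partial_{\omega_j}\Xi=\ell^B\mathcal I(1+\cO(\ell^9))$ on $[-\Lambda,\Lambda]$, and the second claim follows by a change of variables.
\end{proof}

The next statement is the only consequence of chaos that we need, apart from Lemma~\ref{l:thin} and the dispersive estimate.

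\begin{prop}\label{p:classical}
If $L/\Lambda$ is large enough, the following holds for $L\leq t\leq2L$.
\begin{enumerate}
\item For every $k$, one has $\bP_j(\varphi_\omega^t\rho\in\cU_k)\leq\ell\Lambda^C$.
\item One has $\bP_j(\varphi_\omega^t\rho\in\cT(\emptyset))\leq\ell$.
\item With $\bP_j$-probability at least $1-\ell^c$, there is no $k$ such that $\varphi_\omega^t\rho\in\cU_k$ and the trajectory comes within $3\ell$ of $x_k$ during $[0,t]$.
\item If $\|V\|_{\cC^1}\leq2$, $\overline V=0$ and $|\delta|\leq1$, then
$$\bE_j\Big[V(\varphi_\omega^t\rho)\,e^{i\delta\int_0^tV(\varphi_\omega^s\rho)ds}\Big]=\frac{i\delta\sigma_g^2(V)}{2|\xi|}+\cO(\delta^2\Lambda+\ell).$$
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{l:shadow}, we may replace the trajectory by the ray $\rho_\alpha$, where $\alpha$ is random with a density $p$ such that $\int|p'|\leq\ell^{-B-1}$. The time $t$ corresponds to the radius $s_1=1+|\xi|t\in[L/4,9L]$. Fix a multiple $L_0$ of $\Lambda$ such that $J(L_0,\cdot)\geq\ell^{-B-1}$ and $e^{-L_0/n}\leq\ell$. On a circle of radius $s\geq L_0$, the law of the ray has the density $p/J$ with respect to $dy$. By~\eqref{e:polar}, this density is bounded in $W^{1,1}(dy)$. Cut the circle into arcs of length between $1/2$ and $1$. Then
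\begin{equation}\label{e:arcs}
\text{an event of length at most $\eta$ in each arc has probability at most $C\eta$.}
\end{equation}
Integrating by parts on each arc and using~\eqref{e:mixing}, we also get, for $\int fd\mu=0$ and $s'\geq s\geq L_0$,
\begin{equation}\label{e:weighted}
\big|\bE[G(\alpha)f(\rho_\alpha(s'))]\big|\leq Ce^{-(s'-s)/n}\|f\|_{\cC^1}\big(\|G\|_\infty+\|\partial_yG\|_\infty\big),
\end{equation}
where $\partial_y$ is taken at the radius $s$. The test functions $f$ used below have $\cC^1$ norm at most $\ell^{-C}$, with $C$ independent of $L$. We choose $L\geq20(L_0+R+1)$ so large that, by~\eqref{e:weighted} with $G=1$, they satisfy
\begin{equation}\label{e:equi}
\forall s\geq L/5,\qquad\bE f(\rho_\alpha(s))=\int fd\mu+\cO(\ell^2).
\end{equation}

(1) Let $m\geq L_0$ be an integer. Given an arc at radius $m$, the rays that pass within $4\ell$ of $x_k$ between the radii $m$ and $m+1$ form a subset of length $\cO(\ell)$, because only $\cO(1)$ lifts of $x_k$ are involved. We apply~\eqref{e:arcs} and sum over $\cO(\Lambda)$ values of $m$.

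(2) By Lemma~\ref{l:thin}, the $\ell$-neighborhood of $\cT(\emptyset)$ has measure at most $\ell^2\Lambda^C$. We apply~\eqref{e:equi} to a cutoff supported in it.

(3) On the complementary event, the ray passes within $4\ell$ of one center $x_k$ at two radii $s,s'$, with $s'-s\geq\tau/2$ and $s'\in[L/4,10L]$. Consider first the case $s'-s\geq R$, with $s'\in[m,m+1]$. Below the radius $m+1-R$, the rays through a given arc of radius $m$ stay within $\ell^c$ of one of them. By (P1), this leaves $\ell^{c-1}\Lambda^C$ possible values of $k$ for that arc. As in~(1), each of them accounts for a length $\cO(\ell)$. So this case has probability at most $\ell^c\Lambda^C$.

If $s'-s\leq R$, the ray passes near two distinct lifts of $x_k$. By convexity of the distance, $\rho_\alpha(s)$ is within $C\ell$ of the initial covector of a geodesic loop at $x_k$ of length at most $R+1$. There are at most $CK\ell^{-1/4}$ such loops in all. Hence $\rho_\alpha(\lfloor s\rfloor)$ lies in a fixed union of that many tubes of length $1$ and radius $C\ell$. By~\eqref{e:equi}, this case has probability at most $\ell^{3/4}\Lambda^C$.

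(4) Put $V_s=V(\rho_\alpha(s))$, $\delta'=\delta/|\xi|$ and $G_s=\exp(i\delta'\int_1^sV_{s'}ds')$. One has $|G_s-1|\leq C|\delta|\Lambda$. Rays converge exponentially in the past, so $|\partial_yG_s|\leq C|\delta|$ at the radius $s$. Write
$$G_{s_1}=G_{s_1-L_0}+i\delta'\int_{s_1-L_0}^{s_1}V_s\,ds+i\delta'\int_{s_1-L_0}^{s_1}V_s(G_s-1)\,ds,$$
multiply by $V_{s_1}$ and take expectations. By~\eqref{e:weighted}, the first term gives $\cO(\ell)$ and the third gives $\cO(\delta^2\Lambda)$. For the second, we apply~\eqref{e:equi} to $f=V\cdot V\circ\varphi^{s_1-s}$ and then~\eqref{e:mixing}. It gives $i\delta'\sigma_g^2(V)/2+\cO(\ell)$.
\end{proof}

\section{Outgoing states}\label{s:outgoing}

\subsection{Conventions}
The unitary map $u\mapsto e^{w_\omega}u$ conjugates $-\hbar^2\Delta_{g_\omega}/2$ to
$$P_\omega:=-\tfrac{\hbar^2}{2}e^{-w_\omega}\Delta_{g_0}e^{-w_\omega}\quad\text{on}\quad L^2:=L^2(M,g_0).$$
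Fix a real $V$ with $\|V\|_{\cC^r}\leq2$, a number $|\delta|\leq1$ and a time interval $I$. We denote by $U_\omega^t$, or $U^t$, the propagator of $P_\omega+\hbar\delta\mathbf 1_I(\cdot)V$ over a time interval of length $t$. The estimates are uniform in $I$, so we do not record the initial time, and products are understood over consecutive intervals.

A symbol is \emph{tame} if it is supported in a fixed compact subset of $T^*M\setminus0$ and its $\cC^{D+2}$ norm is at most $\ell^{-C}$. Tameness is preserved by composition with $\varphi_\omega^t$ for $|t|\leq2L$. An error is \emph{negligible} if it is $\cO(\hbar^{c_0}\ell^{-C})$ for a universal $c_0>0$, relative to the norms of the vectors involved. We write $\approx$ for equality up to such an error. By appendix~\ref{a:sc}, the errors in the calculus of tame symbols are negligible, and they remain so when we sum $\ell^{-C}$ of them. Finitely many exponents $c_0$ and $C$ occur below. \emph{We fix $\beta$ so small that all negligible errors are at most $\ell^A$.}

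Let $\chi_0,\chi_1,\chi_2\in\cC_c^\infty((1/4,4),[0,1])$, with $\chi_0=1$ near $[1/2,2]$ and $\chi_{i+1}=1$ near $\supp\chi_i$. We view them as functions of $|\xi|$. Choose $a_j,\tilde a_j:S^*M\to[0,1]$, with $\cC^{D+2}$ norms at most $\ell^{-C}$, such that $a_j=1$ on the covectors with target $j$, $\tilde a_j=1$ on $\supp a_j$, and $\supp\tilde a_j\subset\cU_j$. Fix a smooth $\varrho\geq0$ on $[0,\infty)$ with $x\varrho(x)^2\leq1$, and with equality for $x\geq1/2$. Set
$$\Sigma_H:=\sum_{j\notin H}a_j^2,\qquad\theta_H:=1-\Sigma_H\varrho(\Sigma_H)^2,\qquad\Pi_j:=\Op\big(\chi_2a_j\varrho(\Sigma_\emptyset)\big).$$
Then $0\leq\theta_H\leq1$ and $\supp\theta_H\subset\cT(H)$, and
$$\sum_j\Pi_j^*\Pi_j\approx\Op\big(\chi_2^2(1-\theta_\emptyset)\big).$$
None of these objects depends on $\omega$.

We work in the space $L^2(\Omega;L^2)$ of random states. There $U^t$ is unitary, and the $\bE_j$ are commuting orthogonal projections. If $\omega^{(k)}$ is obtained from $\omega$ by resampling $\omega_k$, we put
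$$\cN(\Psi):=\sum_k\|(1-\bE_k)\Psi\|^2=\frac12\sum_k\bE\|\Psi(\omega)-\Psi(\omega^{(k)})\|^2,\qquad\|\Psi\|_\cN^2:=\|\Psi\|^2+\cN(\Psi).$$
We use the same notation for scalar functions on $\Omega$. An \emph{outgoing state} is a sum
\begin{equation}\label{e:outgoing}
\Phi=\sum_j\Op(\chi_0a_j)\Phi_j\quad\text{with}\quad\bE_j\Phi_j=\Phi_j,\qquad\text{and we set}\quad[\Phi]^2:=\sum_j\|\Phi_j\|_\cN^2.
\end{equation}
We measure the failure of $\Psi$ to be outgoing by $\|(1-\cA)\Psi\|$, where
$$\cA:=\sum_j\Pi_j^*\Pi_j\bE_j.$$
Since $0\leq\cA\leq\sum_j\Pi_j^*\Pi_j\leq2$, we have $\|1-\cA\|\leq1$.

\subsection{Propagation of outgoing states}
We first check that a solution comes to depend on the scatterers only slowly.

\begin{lemm}\label{l:gradient}
Let $0\leq t\leq\ell^{-1}$ and $v\in L^2$. If each $\omega^{(k)}\in\Omega$ differs from $\omega$ only in the $k$-th coordinate, then
$$\sum_k\big\|(U_\omega^t-U_{\omega^{(k)}}^t)\Op(\chi_1)v\big\|^2\leq\Lambda^C(1+t)^2\|v\|^2.$$
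\end{lemm}
\begin{proof}
Let $\zeta_k$ be a cutoff equal to $1$ on the directions whose geodesic of length $5$ passes within $2\ell$ of $x_k$, and supported where it passes within $3\ell$. By (P1), $\sum_k\zeta_k^2\leq\Lambda^C$. By~\eqref{e:local}, the two propagators over a time at most $1$ agree on $\Op(\chi_2(1-\zeta_k))$ up to a negligible error. A telescoping sum and~\eqref{e:energy} then bound the norm in the $k$-th term by
$$2\sum_{0\leq i\leq t}\|\Op(\chi_2\zeta_k)U_\omega^i\Op(\chi_1)v\|,$$
up to a negligible error. We conclude by the Cauchy--Schwarz inequality and~\eqref{e:square}.
\end{proof}

\begin{lemm}\label{l:step}
Let $\Phi$ be as in~\eqref{e:outgoing}, possibly with $\chi_1$ in place of $\chi_0$. For $L\leq t\leq2L$,
$$\|(1-\cA)U^t\Phi\|\leq\ell^c[\Phi].$$
\end{lemm}
\begin{proof}
Write $\chi$ for the cutoff used in $\Phi$. Let $b_\omega^1,\dots,b_\omega^K$ be tame symbols that depend on $\omega$. We claim that, up to a negligible error,
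\begin{equation}\label{e:average}
\sum_k\|\Op(b_\omega^k)\Phi\|^2\leq\Lambda^C\Big(\sup_j\ \sup_{\supp(\chi a_j)}\bE_j\sum_k|b_\omega^k|^2\Big)\sum_j\|\Phi_j\|^2,
\end{equation}
where the supremum also runs over the remaining variables. Indeed,
$$\Op(b_\omega^k)\Phi\approx\sum_j\Op(\chi_2\tilde a_j)\Op(b_\omega^k\chi a_j)\Phi_j.$$
By~\eqref{e:square}, the left side of~\eqref{e:average} is at most $\Lambda^C\sum_j\la\Phi_j,\Op(\chi^2a_j^2\sum_k|b_\omega^k|^2)\Phi_j\ra$. As $\Phi_j$ does not depend on $\omega_j$, we may apply $\bE_j$ to the symbol in the $j$-th term. The claim follows from~\eqref{e:norm}.

Now put $\Psi=U^t\Phi$. By~\eqref{e:energy},
$$(1-\cA)\Psi\approx\Op(\chi_2^2\theta_\emptyset)\Psi+\sum_k\Pi_k^*(1-\bE_k)\Pi_k\Psi.$$
By the Egorov theorem, \eqref{e:average} and Proposition~\ref{p:classical}(2), the first term has squared norm at most $\ell\Lambda^C[\Phi]^2$. The second has squared norm at most $2\sum_k\|(1-\bE_k)\Pi_k\Psi\|^2$.

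Whether a $g_\omega$-trajectory comes within $2\ell$ of $x_k$ during $[0,t]$ does not depend on $\omega_k$, and the same is true for $3\ell$. So there is a cutoff $0\leq\zeta_k\leq1$, independent of $\omega_k$ and with $\chi_2\zeta_k$ tame, that equals $1$ on the initial covectors of the first kind and is supported in those of the second kind. By~\eqref{e:local}, $U_\omega^t\Op(\chi_2(1-\zeta_k))$ is independent of $\omega_k$ up to a negligible error. Hence
$$(1-\bE_k)\Pi_k\Psi\approx(1-\bE_k)\Pi_kU^t\Op(\chi_2\zeta_k)\Phi+\Pi_kU^t\Op(\chi_2(1-\zeta_k))(1-\bE_k)\Phi.$$
Let $\pi_k$ be the symbol of $\Pi_k$, so that $\sum_k\pi_k^2\leq1$. By the Egorov theorem, up to a negligible error,
$$\|(1-\bE_k)\Pi_k\Psi\|\leq\|\Op(\zeta_k\,\pi_k\circ\varphi_\omega^t)\Phi\|+\|\Op((1-\zeta_k)\,\pi_k\circ\varphi_\omega^t)(1-\bE_k)\Phi\|.$$
By~\eqref{e:average} and Proposition~\ref{p:classical}(3), the squares of the first terms sum to at most $\ell^c\Lambda^C[\Phi]^2$. The state $(1-\bE_k)\Phi$ is again of the form~\eqref{e:outgoing}, with components $(1-\bE_k)\Phi_j$. By~\eqref{e:average} and Proposition~\ref{p:classical}(1), the square of the second term is at most $\ell\Lambda^C\sum_j\|(1-\bE_k)\Phi_j\|^2$. The sum over $k$ of these bounds is $\ell\Lambda^C\sum_j\cN(\Phi_j)$.
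\end{proof}

\begin{prop}\label{p:long}
For an outgoing state $\Phi$ and $L\leq t\leq\ell^{-1}$, one has $\|(1-\cA)U^t\Phi\|\leq\ell^ct^2[\Phi]$.
\end{prop}
\begin{proof}
For $t\leq2L$ this is Lemma~\ref{l:step}. Put $\Psi_t=U^t\Phi$. Since $\Phi\approx\Op(\chi_1)\Phi$, Lemma~\ref{l:gradient} gives $\|\Psi_t\|_\cN\leq\Lambda^Ct[\Phi]$. By~\eqref{e:energy}, $\Psi_t\approx\Op(\chi_1)\Psi_t$, and therefore
$$\cA\Psi_t\approx\Phi':=\sum_j\Op(\chi_1a_j)\Phi_j',\qquad\Phi_j':=\Op\big(\chi_2a_j\varrho(\Sigma_\emptyset)^2\big)\bE_j\Psi_t.$$
By~\eqref{e:square}, $[\Phi']\leq\Lambda^C\|\Psi_t\|_\cN$. Write $\Psi_{t+L}=U^L(1-\cA)\Psi_t+U^L\cA\Psi_t$. We use $\|1-\cA\|\leq1$ for the first term and Lemma~\ref{l:step} for the second, and we get
$$\|(1-\cA)\Psi_{t+L}\|\leq\|(1-\cA)\Psi_t\|+\ell^c\Lambda^Ct[\Phi].$$
It remains to sum these inequalities and to decrease $c$.
\end{proof}

\subsection{A dispersive estimate}
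Call a tame symbol $b$ \emph{narrow} if $0\leq b\leq1$ and $\varphi_\omega^t(\supp b)$ has diameter $\cO(1/\Lambda)$ for all $0\leq t\leq R$. We prove the next lemma in full because our metrics are not smooth.

\begin{lemm}\label{l:dispersion}
There is an integer $n_*$, independent of $\hbar$, such that
$$\Op(b_{n_*})U_\omega^R\cdots\Op(b_1)U_\omega^R\Op(b_0)$$
has negligible norm on $L^2$ whenever $b_0,\dots,b_{n_*}$ are narrow.
\end{lemm}
\begin{proof}
In this proof the geometry is that of $g_\omega$. If $\varphi_\omega^R(\supp b_i)$ misses $\supp b_{i+1}$ for some $i$, the Egorov theorem gives the result. Otherwise, we lift the supports to sets $D_i$ of diameter $o(1)$ over the universal cover, in such a way that $\varphi_\omega^R(D_i)$ meets $D_{i+1}$. Choose $x_-$ at distance $2$ behind a point of $D_0$, and $x_+$ at distance $2$ ahead of a point of $D_{n_*}$. Let $\vartheta^-(x,\xi)$ be the angle of $\xi$ with the direction pointing away from $x_-$, and $\vartheta^+(x,\xi)$ its angle with the direction pointing to $x_+$. Along the flow,
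$$\dot\vartheta^\pm=\pm|\xi|_\omega\varkappa^\pm\sin\vartheta^\pm,$$
where $\varkappa^\pm\geq c$ are the curvatures of the circles around $x_\pm$. By induction on $i$, forward for $\vartheta^-$ and backward for $\vartheta^+$, we get $\vartheta^\pm=o(1)$ on each $D_i$, and $D_i$ stays at distance at least $3/2$ from $x_\pm$. The difference $\vartheta^+-\vartheta^-$ depends on $x$ only. On $D_i$, its derivative in the direction normal to $\xi$ has modulus $\varkappa^++\varkappa^-+o(1)$. Hence
\begin{equation}\label{e:bracket}
|\{\vartheta^-,\vartheta^+\}|\geq c\quad\text{near }D_i.
\end{equation}
Let $\vartheta_i^\pm$ be real symbols on $T^*M$, bounded in $\cC^{D+4}$, that agree near $\supp b_i$ with the functions $\vartheta^\pm$ near $D_i$.

The equation for $\vartheta^-$ gives $b_i\,(\vartheta_{i+1}^-b_{i+1})\circ\varphi_\omega^R=m_i\vartheta_i^-b_i$, with $m_i$ tame and $|m_i|\leq e^{-cR}$. Therefore
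$$\Op(\vartheta_{i+1}^-)\Op(b_{i+1})U^R\Op(b_i)=U^R\Op(m_i)\Op(\vartheta_i^-)\Op(b_i)+\cO(\hbar\ell^{-C}).$$
Take $n_*=2n_1$, where $n_1$ is a constant such that $(2e^{-cR})^{n_1}\leq\hbar$. Let $\tilde b$ be a real tame cutoff, equal to $1$ on $\supp b_{n_1}$ and supported within $\ell$ of it. For unit vectors $f,f'$, set
$$v=\Op(b_{n_1})U^R\cdots\Op(b_0)f,\qquad v'=\big(\Op(b_{n_*})U^R\cdots\Op(b_{n_1+1})U^R\Op(\tilde b)\big)^*f'.$$
We have to show that $\la v',v\ra\approx\la v',\Op(\tilde b)v\ra$ is negligible. We iterate the last identity, and its analogue for $\vartheta^+$ backward in time. Dropping the index $n_1$, we obtain
\begin{equation}\label{e:lagrangian}
\|\Op(\vartheta^-)v\|+\|\Op(\vartheta^+)v'\|\leq\hbar\ell^{-C}.
\end{equation}

Let $\eta=\hbar^{1/(4D+4)}$, let $\zeta\in\cC_c^\infty(\IR,[0,1])$ be equal to $1$ near $0$, and let $Z$ be a primitive of $\zeta^2$. The symbol $\tilde b\,(1-\zeta(\vartheta^+/\eta))$ is the product of $\vartheta^+$ with a symbol of $\cC^D$ norm at most $\ell^{-C}\eta^{-D-1}$. By~\eqref{e:lagrangian} for $v'$, its contribution to $\la v',\Op(\tilde b)v\ra$ is negligible. For the remaining part we use~\eqref{e:bracket} and compute
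$$\frac i\hbar\Big[\Op(\vartheta^-),\Op\Big(\frac{\tilde b^2Z(\vartheta^+/\eta)}{\{\vartheta^-,\vartheta^+\}}\Big)\Big]=\frac1\eta\Op\big(\tilde b\,\zeta(\vartheta^+/\eta)\big)^*\Op\big(\tilde b\,\zeta(\vartheta^+/\eta)\big)+\cO(\ell^{-C}).$$
By~\eqref{e:lagrangian} for $v$, the expectation of the left side in the state $v$ is $\cO(\ell^{-C})$. So $\|\Op(\tilde b\,\zeta(\vartheta^+/\eta))v\|\leq\eta^{1/2}\ell^{-C}$, which is negligible.
\end{proof}

\subsection{Weighted solutions become outgoing}
Fix $\chi\in\cC_c^\infty((1/2,2))$ with $|\chi|\leq1$. Let $v_0=\Op(\chi(|\xi|))f$, where $\|f\|\leq1$ and $f$ does not depend on $\omega$. The main result of this section allows an arbitrary weight in front of the solution.

\begin{prop}\label{p:release}
There are $\kappa_1\in(0,\beta]$ and $t_1=\cO(|\log\hbar|)$ such that, for all $F\in L^2(\Omega)$ and $t_1\leq t\leq\hbar^{-\kappa_1}$,
$$\|(1-\cA)(F\,U^tv_0)\|\leq\hbar^{\kappa_1}\|F\|_\cN.$$
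\end{prop}
\begin{proof}
At each of the times $iR$, $0\leq i\leq n_*$, we release the part of the state that has a target which is unvisited and receives little mass. Let $\iota>0$ be small. For each $\omega$, we define $v_i\in L^2$ and sets of indices $Q_i\subset H_i\subset Q_{i+1}$, starting from $Q_0=\emptyset$. Put
$$H_i:=Q_i\cup\{j:\|\Op(\chi_2a_j)v_i\|^2>\ell^\iota\}.$$
Let $Q_{i+1}$ consist of $H_i$ and of the indices of the centers within $\ell\Lambda^5$ of the projection of $\Gamma(H_i)$. Set
$$v_{i+1}:=U^R_{\omega|Q_{i+1}}\Op(\chi_2\theta_{H_i})v_i,$$
where $\omega|Q$ is $\omega$ with the coordinates outside $Q$ replaced by $0$. By Lemma~\ref{l:thin}, the trajectories issued from $\supp(\chi_2\theta_{H_i})$ avoid the other scatterers up to time $R$. So~\eqref{e:local} gives $v_{i+1}\approx U_\omega^R\Op(\chi_2\theta_{H_i})v_i$. In particular $\|v_i\|\leq2$. Cutoffs in $|\xi|_\omega$ commute with all these operators up to negligible errors, so $v_i\approx\Op(\chi_0)v_i$.

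The released part is $z_i:=\sum_j\Op(\chi_0a_j)z_{i,j}$, where $z_{i,j}=0$ for $j\in H_i$ and
$$z_{i,j}:=\Op\big(\chi_2\varrho(\Sigma_{H_i})^2\big)\Op(\chi_2a_j)v_i\quad\text{for }j\notin H_i.$$
Then $v_i\approx z_i+\Op(\chi_2\theta_{H_i})v_i$. For $t\geq t_1:=(n_*+1)R+L$, this yields
\begin{equation}\label{e:release}
U^tv_0\approx\sum_{i=0}^{n_*}U^{t-iR}z_i+U^{t-(n_*+1)R}v_{n_*+1}.
\end{equation}

\emph{The trapped part.} By~\eqref{e:square}, $|H_i|\leq|Q_i|+\Lambda^C\ell^{-\iota}$. By (P1), $|Q_{i+1}|\leq\Lambda^C(1+|H_i|)^2$. Thus all the numbers $\Lambda^C(1+|H_i|)^2$ with $i\leq n_*$ are at most $N_*:=\ell^{-3^{n_*+1}\iota}$. We fix $\iota$ so small that $N_*^{n_*+1}\leq\ell^{-c}$, where $c\leq1$ is the exponent of Proposition~\ref{p:long}. Cut $\Gamma(H_i)$ into segments of length $\Lambda^{-1}$, thickened by $\ell^{1/2}$, and cut the range of $|\xi|$ into intervals of length $\Lambda^{-2}$. A subordinate partition of unity writes $\chi_2\theta_{H_i}$ as a sum of at most $N_*$ narrow symbols. Hence $v_{n_*+1}$ expands into at most $\ell^{-1}$ terms to which Lemma~\ref{l:dispersion} applies. It is negligible for every $\omega$.

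\emph{The released parts.} An induction on $i$ shows that, if $\omega'$ agrees with $\omega$ on $Q_i(\omega)$, then $Q_i$ and $v_i$ take the same values at $\omega$ and $\omega'$. This implies that $z_{i,j}$ \emph{does not depend on} $\omega_j$. Indeed, let $\omega$ and $\omega'$ differ only at $j$. Either $j$ belongs to both $Q_i(\omega)$ and $Q_i(\omega')$, and $z_{i,j}$ vanishes at both points, or $Q_i$ and $v_i$ coincide at the two points. We can thus write
$$Fz_i=\Phi^i+\sum_j\big((1-\bE_j)F\big)\Op(\chi_0a_j)z_{i,j},\qquad\Phi^i:=\sum_j\Op(\chi_0a_j)\bE_j(Fz_{i,j}).$$
Since $\|z_{i,j}\|^2\leq C\ell^\iota$ for every $\omega$, the second term has squared norm at most $\Lambda^C\ell^\iota\cN(F)$ by~\eqref{e:square}.

The state $\Phi^i$ is outgoing. For every $\omega$ we have $\sum_j\|z_{i,j}\|^2\leq\Lambda^C$, and the vector $(z_{i,j})_j$ is unchanged when we resample a variable outside $Q_i(\omega)$. The second formula for $\cN$ then gives
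$$[\Phi^i]^2\leq\sum_j\|Fz_{i,j}\|_\cN^2\leq\Lambda^CN_*\|F\|_\cN^2.$$
Multiplication by $F$ commutes with $U^t$. So~\eqref{e:release} and Proposition~\ref{p:long} give
$$\|(1-\cA)(F\,U^tv_0)\|\leq\Lambda^C\big(\ell^{c/2}t^2+\ell^{\iota/2}\big)\|F\|_\cN,$$
which proves the proposition for $\kappa_1$ small.
\end{proof}

\section{Proof of Theorems~\ref{t:main} and~\ref{t:BW}}\label{s:proof}

Assume that $\overline V=0$ and $\sigma:=\sigma_g(V)>0$ for the reference metric. Set $\kappa=\kappa_1/30$. Let $T\leq\hbar^{-\kappa}$, and let $I_1,I_2\subset[0,T]$ be disjoint intervals, possibly empty. For $i=1,2$, let $u_i(t)$ be the evolution of $v_0$ under $P_\omega+\hbar\delta\mathbf 1_{I_i}(t)V$. Theorem~\ref{t:main} corresponds to $I_1=[0,T]$ and $I_2=\emptyset$, and the general case serves for Theorem~\ref{t:BW}. Put
$$\delta(t):=\delta\,(\mathbf 1_{I_1}-\mathbf 1_{I_2})(t),\qquad G_t(\lambda):=\chi_1(\lambda)\exp\Big(-\frac{\sigma^2}{2\lambda}\int_t^T\delta(s)^2ds\Big).$$
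The error in the golden rule is
$$X(\omega):=\la u_1(T),u_2(T)\ra-\la v_0,\Op(G_0(|\xi|))v_0\ra.$$

\subsection{The golden rule with a weight}

\begin{prop}\label{p:weighted}
Set $\eta:=C|\delta\log\hbar|(1+\sigma^{-2})$, with $C$ large enough. For every real $F\in L^2(\Omega)$,
$$\big|\bE[F^2X]\big|\leq\eta\,\bE[F^2]+\hbar^{13\kappa}\|F\|_\cN^2.$$
\end{prop}
\begin{proof}
Let $t_1\leq t\leq T$, let $\Psi_i=Fu_i(t)$, and let $b_\omega$ be a bounded tame symbol. We first show that
\begin{equation}\label{e:fidelity}
|\la\Psi_1,\Op(b_\omega)\Psi_2\ra|\leq C\Big(\sup_j\sup_{\cU_j}|\bE_jb_\omega|\Big)\bE[F^2]+C\hbar^{\kappa_1/2}\|F\|_\cN^2.
\end{equation}
By Proposition~\ref{p:release}, we may replace $\Psi_2$ by $\cA\Psi_2$. Up to a negligible error, the scalar product becomes
$$\sum_j\la\Pi_j\Psi_1,\Op(\tilde a_jb_\omega)\Pi_j\bE_j\Psi_2\ra.$$
Up to a negligible error we also have $\sum_j\Pi_j^*\Pi_j\leq1$, and hence
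$$\sum_j\|\Pi_j(1-\bE_j)\Psi_1\|^2\leq\la\Psi_1,(1-\cA)\Psi_1\ra\leq2\hbar^{\kappa_1}\|F\|_\cN^2.$$
By the Cauchy--Schwarz inequality, we may therefore replace $\Psi_1$ by $\bE_j\Psi_1$ in the $j$-th term. Both vectors are now independent of $\omega_j$, so $b_\omega$ can be replaced by $\bE_jb_\omega$. Then~\eqref{e:fidelity} follows from~\eqref{e:norm}.

Consider $y(t):=\la u_1(t),\Op(G_t(|\xi|_\omega))u_2(t)\ra$. By~\eqref{e:energy}, $X=y(T)-y(0)+\cO(\ell)$. The functions $G_t$ are bounded in $\cC^\infty$ and $|\xi|_\omega$ is conserved by the flow. Hence
$$y'(t)=\Big\la u_1(t),\Op\Big(\Big(i\delta(t)V+\frac{\delta(t)^2\sigma^2}{2|\xi|_\omega}\Big)G_t(|\xi|_\omega)\Big)u_2(t)\Big\ra+\cO(\hbar).$$
We use the bound $|y'|\leq C(|\delta|+\hbar)$ when $t\leq t_1+L$, and when $[t-L,t]$ contains an endpoint of $I_1$ or $I_2$. These times form a set of measure $\cO(|\log\hbar|)$. At the other times, \eqref{e:twisted} gives $y'(t)\approx\la u_1(t-L),\Op(b_\omega)u_2(t-L)\ra$, with
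$$b_\omega=\Big(i\delta(t)V\circ\varphi_\omega^L+\frac{\delta(t)^2\sigma^2}{2|\xi|_\omega}\Big)e^{i\delta(t)\int_0^LV\circ\varphi_\omega^sds}\,G_t(|\xi|_\omega).$$
By Proposition~\ref{p:classical}(4), the two terms of order $\delta(t)^2$ in $\bE_jb_\omega$ cancel on $\cU_j$, and
$$\sup_{\cU_j}|\bE_jb_\omega|\leq C|\delta(t)|^3\Lambda\sup G_t+C\ell.$$
Finally, $\int_0^T\delta(t)^2\sup G_t\,dt\leq8\sigma^{-2}$. We apply~\eqref{e:fidelity} and integrate in $t$. The remaining errors are $\cO(T\hbar^{15\kappa})\|F\|_\cN^2$.
\end{proof}

\subsection{Concentration}\label{ss:concentration}

\begin{prop}\label{p:tail}
One has $\bP(|X|\geq2\eta+\hbar^\kappa)\leq\exp(-\hbar^{-\kappa})$.
\end{prop}
\begin{proof}
Lemma~\ref{l:gradient} gives $\sum_k|X(\omega)-X(\omega^{(k)})|^2\leq\hbar^{-3\kappa}$ for all choices of $\omega$ and $\omega^{(k)}$. Let $Y$ be one of $\pm\operatorname{Re}X$ and $\pm\operatorname{Im}X$, and set
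$$\Omega_i:=\{Y\geq\eta+\hbar^{13\kappa}+i\hbar^{3\kappa}\},\qquad i\geq1.$$
Let $F$ be the piecewise affine function of $Y$ that vanishes outside $\Omega_i$ and equals $1$ on $\Omega_{i+1}$. The pair $(\omega,\omega^{(k)})$ is exchangeable, and $F(\omega)=F(\omega^{(k)})$ unless one of the two points lies in $\Omega_i$. Hence
$$\cN(F)\leq\bE\Big[\mathbf 1_{\Omega_i}(\omega)\sum_k|F(\omega)-F(\omega^{(k)})|^2\Big]\leq\hbar^{-9\kappa}\bP(\Omega_i).$$
Proposition~\ref{p:weighted} now gives
$$\hbar^{3\kappa}\bP(\Omega_{i+1})\leq\bE\big[F^2(Y-\eta-\hbar^{13\kappa})\big]\leq\hbar^{13\kappa}\cN(F)\leq\hbar^{4\kappa}\bP(\Omega_i).$$
So $\bP(\Omega_{i+1})\leq\hbar^\kappa\bP(\Omega_i)$. We iterate up to $i=\lfloor\hbar^{-2\kappa}/4\rfloor$ and sum over the four choices of $Y$.
\end{proof}

\subsection{Conclusion}\label{ss:conclusion}
We return to the random metric $g=e^{2w}g_0$, and we identify $L^2(M,g)$ with $L^2$ by $u\mapsto e^wu$. Set $\nu=\kappa/7$. From here on, the semiclassical parameter in the previous statements is a dyadic number $h$, and $\chi_h:=\chi(h\sqrt{-\Delta_g})$. Given $f$, let $u_1,u_2$ be the evolutions of $\chi_hf$ under $-h^2\Delta_g/2+h\delta\mathbf 1_{I_i}(t)(V-\overline V)$, and put
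$$X_w:=\la u_1(T),u_2(T)\ra-\Big\la\chi_hf,\exp\Big(-\frac{\delta^2\sigma_g^2(V)(|I_1|+|I_2|)}{2h\sqrt{-\Delta_g}}\Big)\chi_hf\Big\ra.$$

\begin{prop}\label{p:as}
For almost every $w\in\cG_n$, the following holds for all $\chi\in\cC_c^\infty((1/2,2))$ and all smooth $V$ with $\sigma_g(V)>0$. If $\delta\log h\to0$, then $X_w\to0$ as $h\to0$. The convergence is uniform in $T\leq h^{-2\nu}$, in $I_1$ and $I_2$, and in $f$ among the vectors $e_N$ and $e^wf_N/\|e^wf_N\|$ with $N\leq\exp(h^{-\nu})$.
\end{prop}
\begin{proof}
By density and scaling, it is enough to treat one $\chi$ with $|\chi|\leq1$, and to take $\|V\|_{\cC^r}\leq1$. This ball has an $h^{3\nu}$-net for the $\cC^1$ norm with at most $\exp(Ch^{-6\nu})$ elements. Replace $V$ by the nearest element, and round $\delta$, $T$ and the endpoints of the intervals to multiples of $h^{3\nu}$. By the Duhamel formula and~\eqref{e:mixing}, this changes $X_w$ by $\cO(h^\nu)$. We are left with at most $\exp(Ch^{-6\nu})$ choices of the parameters.

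Let $\mathcal B_h$ be the event that $w\in\cG_n$ and that, for one of these choices, $\sigma_g(V)\geq1/|\log h|$ and $|X_w|>4\eta+2h^\kappa$, where $\eta$ is computed with $\sigma_g(V)$. We realize $w$ as in paragraph~\ref{ss:scatterers}. Outside an event of probability $\ell^{-C}e^{-c\Lambda^2}$, on $\mathcal B_h$ we have $\omega\in\Omega$ and the centers are well spread for $w$.

Freeze the centers and $w'$, and consider the set of $\omega\in\Omega$ for which $\mathcal B_h$ occurs with well spread centers. If it is not empty, take one of its points as $\omega^*$. For any other point $\omega$ of this set, the means of $V$ for $g_\omega$ and for the reference metric differ by $\cO(\ell)$. So do the initial vectors, by~\eqref{e:functional}. So do the variances: both metrics satisfy~\eqref{e:mixing}, and their flows are $\ell^2$-close up to time $n\Lambda$ if $A$ was chosen large enough. Hence $X_{w_\omega}=X(\omega)+\cO((1+T)\ell)$, where $X$ is defined with the vector $f$ that corresponds to $\omega^*$. Proposition~\ref{p:tail} now bounds the probability of $\mathcal B_h$ by
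$$\ell^{-C}e^{-c\Lambda^2}+\exp(Ch^{-6\nu}-h^{-7\nu}).$$
This is summable over dyadic $h$, and we conclude by the Borel--Cantelli lemma.
\end{proof}

The sets $\cG_n$ cover all negatively curved metrics, so it remains to prove the theorems for a metric as in Proposition~\ref{p:as}. Subtracting a constant from $V$ only removes the phase factor, and we assume that $\overline V=0$. Choose a real $\chi\in\cC_c^\infty((1/2,2))$ such that $\sum_{h\in2^{\mathbb Z}}\chi(h\lambda)^2=1$ for $\lambda>0$. The equations~\eqref{e:schrodinger} at time $t$ are the equations with parameter $h$ at time $t'$ and with coupling $\delta$, where
\begin{equation}\label{e:scaling}
t'=\frac{t\hbar}{h},\qquad\delta=\frac{\eps_\hbar h}{\hbar^2},\qquad\text{so that}\quad\frac{\delta^2t'}{h}=\frac{t}{\hbar\tau_\hbar}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Write the overlap as $\la\psi_\hbar,W(t)\psi_\hbar\ra$, with $W(t)$ unitary, and insert $\sum_h\chi_h^2$. By~\eqref{e:osc}, up to an arbitrarily small error, we may keep only the boundedly many $h$ for which $h/\hbar$ lies in a fixed compact subset of $(0,\infty)$. For these $h$ one has $\|[\chi_h,V]\|=\cO(\hbar)$, and so $\|[\chi_h,W(t)]\|=\cO(t\eps_\hbar)=o(1)$. We are left with $\sum_h\la\chi_h\psi_\hbar,W(t)\chi_h\psi_\hbar\ra$. As the data are simple, we may replace $\psi_\hbar$ by a normalized $f_N$ with $N\leq\exp(\hbar^{-\nu/2})$. We apply Proposition~\ref{p:as} to each term, with $I_1=[0,t']$ and $I_2=\emptyset$, and we sum over $h$ using~\eqref{e:scaling}.
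\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:BW}]
Let $h/\hbar\in[1/4,2]$, and let $t'$ and $\delta$ be given by~\eqref{e:scaling} for the time $t\tau_\hbar$. Then $\delta^2t'$ is bounded. Put $W=W(t\tau_\hbar)$ and $G=\exp(-\delta^2t'\sigma_g^2(V)/(2h\sqrt{-\Delta_g}))$. It is enough to show that
$$S_h:=\sum_j\chi(h\lambda_j)^2|\la\phi_j,(W-G)\phi_j\ra|^2=o(h^{-2}).$$
Fix an integer $m$ and set $T=mt'$, which is at most $h^{-2\nu}$ by~\eqref{e:size}. Let $\mathsf U$ be the unperturbed propagator from $0$ to $T$. For $0\leq k<m$, let $\mathsf U_k$ be the propagator that is perturbed during $[kt',(k+1)t')$. The operator $W_k:=\mathsf U_k^*\mathsf U$ is conjugate to $W$ by the unperturbed evolution, so it has the same diagonal entries in the basis $(\phi_j)$. Therefore
$$S_h\leq\Big\|\frac1m\sum_k(W_k^*-G)\chi_h\Big\|_{HS}^2\leq\frac{Ch^{-2}}{m}+\max_{k\neq l}\big|\Tr\chi_h(W_k-G)(W_l^*-G)\chi_h\big|.$$

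We compute the traces in the basis $(e_N)$. The operator $\chi_h$ has rank $\cO(h^{-2})$ and norm $\cO(h^{-1})$ from $L^2$ to $H^1$. By Weyl's law, $\sum_{N>C'h^{-2}}\|\chi_he_N\|^2=\cO(h^{-2}/C')$, with $C'$ as large as we wish. Proposition~\ref{p:as} applies to the other values of $N$. Since $W_kW_l^*=\mathsf U_k^*\mathsf U_l$, it gives
$$\Tr\chi_hW_kW_l^*\chi_h=\Tr\chi_h^2G^2+o(h^{-2})\qquad(k\neq l).$$
The operators $G^{1/2}\chi_h$ correspond to a relatively compact family of cutoffs, on which the convergence in Proposition~\ref{p:as} is uniform. In the same way, we get
$$\Tr\chi_hW_kG\chi_h=\Tr\chi_hG^{1/2}W_kG^{1/2}\chi_h=\Tr\chi_h^2G^2+o(h^{-2}).$$
The four terms of the trace thus cancel up to $o(h^{-2})$, and $\limsup h^2S_h\leq C/m$. We let $m\to\infty$.
\end{proof}

\appendix

\section{Background on semiclassical analysis}\label{a:sc}

We fix a quantization on $(M,g_0)$ by gluing standard quantizations in charts:
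$$\Op(b)u(x)=\sum_i\frac{\chi^i(x)}{(2\pi\hbar)^2}\iint e^{\frac i\hbar\la x-x',\xi\ra}b(x,\xi)(\tilde\chi^iu)(x')\,dx'd\xi,$$
where $\tilde\chi^i=1$ near $\supp\chi^i$. It does not depend on $w$, and $\Op(b)u$ is supported in the projection of $\supp b$ to $M$.

The following facts are standard~\cite[Ch.~4, 5 and~14]{Zw12}. Their proofs involve finitely many derivatives of the symbols and of the coefficients. Hence there is a universal integer $D$ such that they hold for $\cC^D$ symbols supported in a fixed compact set, uniformly for $w$ and $V$ in bounded subsets of $\cC^D$. Let $P_w=-\frac{\hbar^2}{2}e^{-w}\Delta_{g_0}e^{-w}$, and let $p_w$ be its principal symbol. Each of the operators
$$\Op(b)^*-\Op(\bar b),\qquad[V,\Op(b)],\qquad\tfrac i\hbar[P_w,\Op(b)]-\Op(\{p_w,b\})$$
has norm $\cO(\hbar\|b\|_{\cC^D})$. Each of the operators
$$\Op(b)\Op(b')-\Op(bb'),\qquad\tfrac i\hbar[\Op(b),\Op(b')]-\Op(\{b,b'\})$$
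has norm $\cO(\hbar\|b\|_{\cC^D}\|b'\|_{\cC^D})$. The sharp G\aa rding inequality gives
\begin{equation}\label{e:norm}
\|\Op(b)\|\leq\sup|b|+C\hbar^{1/2}\|b\|_{\cC^D}.
\end{equation}
For $\chi\in\cC_c^\infty((0,\infty))$, one has
\begin{equation}\label{e:functional}
\chi(\sqrt{2P_w})=\Op(\chi(\sqrt{2p_w}))+\cO(\hbar).
\end{equation}

We now use the notation of section~\ref{s:outgoing}. Let $(b_j)$ be at most $\ell^{-C}$ tame symbols with $\sum_j|b_j|^2\leq m$, where $m\geq1$. Applying~\eqref{e:norm} to $\sum_j|b_j|^2$ and using duality, we get
\begin{equation}\label{e:square}
\sum_j\|\Op(b_j)v\|^2\leq2m\|v\|^2,\qquad\Big\|\sum_j\Op(b_j)v_j\Big\|^2\leq2m\sum_j\|v_j\|^2.
\end{equation}

\begin{prop}[Egorov theorem]
Let $b$ be tame and $0\leq t\leq2L$. If $U_1^t$ and $U_2^t$ are the propagators of $P_\omega+\hbar\delta_1V$ and $P_\omega+\hbar\delta_2V$, with $|\delta_i|\leq1$, then
\begin{equation}\label{e:twisted}
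(U_1^t)^*\Op(b)U_2^t=\Op\Big(b\circ\varphi_\omega^t\;e^{i(\delta_1-\delta_2)\int_0^tV\circ\varphi_\omega^sds}\Big)+\cO(\hbar\ell^{-C}).
\end{equation}
If $w_{\omega'}=w_\omega$ near the projection of $\varphi_\omega^s(\supp b)$ for all $0\leq s\leq t$, and in particular if $\omega'=\omega$, then
\begin{equation}\label{e:local}
U_{\omega'}^t\Op(b)=\Op(b\circ\varphi_\omega^{-t})U_\omega^t+\cO(\hbar\ell^{-C})=U_\omega^t\Op(b)+\cO(\hbar\ell^{-C}).
\end{equation}
Finally, if $\supp b\subset\supp\chi_i$ with $i\in\{0,1\}$, then for all $0\leq t\leq\ell^{-1}$,
\begin{equation}\label{e:energy}
(1-\Op(\chi_{i+1}))U_\omega^t\Op(b)=\cO(\hbar\ell^{-C}).
\end{equation}
\end{prop}
\begin{proof}
The derivatives of $\varphi_\omega^s$ of order at most $D+2$ are $\cO(e^{C|s|})$, so all the symbols involved are tame. Let $b_t$ be the symbol on the right side of~\eqref{e:twisted}. It solves $\partial_tb_t=\{p_{w_\omega},b_t\}+i(\delta_1-\delta_2)Vb_t$. Hence the derivative in $s$ of $(U_1^s)^*\Op(b_{t-s})U_2^s$ is $\cO(\hbar\ell^{-C})$, which proves~\eqref{e:twisted}.

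For~\eqref{e:local}, we differentiate $(U_{\omega'}^s)^*\Op(b\circ\varphi_\omega^{-s})U_\omega^s$ in the same way. The additional term contains $(P_{\omega'}-P_\omega)\Op(b\circ\varphi_\omega^{-s})$, which vanishes by the support property of $\Op$.

For~\eqref{e:energy}, choose $\chi$ equal to $1$ near $\supp\chi_i$ and such that $\chi_{i+1}=1$ near $\supp\chi$. Since $\{p_{w_\omega},\chi(|\xi|_\omega)\}=0$, the operator $\Op(\chi(|\xi|_\omega))$ commutes with $U_\omega^t$ up to $\cO(\hbar t)$. We insert it in front of $\Op(b)$ and move it to the left.
\end{proof}

\end{document}
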